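\documentclass[prb,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}

\title{Neural networks and the phase transitions of two-dimensional Potts
models: a single configuration suffices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional (2D) $Q$-state Potts models in a temperature
gradient, together with a neural network (NN) trained only on the $Q$ ground
states. We prove, for every $Q\ge2$, that the outputs of the NN on the rows of
one configuration determine both the critical temperature and the order of the
transition, with probability tending to one as the linear size $L$ grows. The
trough in the histogram of the output norms contains of order $L$ rows for a
continuous transition and of order $L^{1/4}$ rows for a first order one. In the
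latter case the front between the two phases converges to an
Ornstein--Uhlenbeck process, which gives the exact limiting profile of the
outputs. This also disproves the width exponent $1/3$ conjectured for this front
by Bonati, D'Elia, and Vicari.
\end{abstract}

\maketitle

\section{Introduction}

Machine learning is now a working tool in much of physics \cite{Carleo}. In
many-body theory, neural networks (NN) are used to recognize phases and to locate
the transitions between them \cite{CM,NLH}. Part of this success is understood:
small networks often measure the magnetization \cite{CM,SW}, and the optimal
outputs of several schemes can be written in terms of the distribution of the
data \cite{AS}.

A particularly economical scheme is due to Li, Tan, and Jiang \cite{LTJ}. They
trained a NN on the $Q$ ground states of the 2D Potts model and followed the norm
$R$ of its output vector. For $Q=2,3,4,5,10$ they found numerically that the drop
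of $R$ marks the critical temperature $T_c$, and that the histogram of $R$ near
$T_c$ reveals the order of the transition. Later work simplified the network
\cite{TLZJ,TPTJ}, treated the weak transition at $Q=5$ \cite{TTJ}, and trained
autoencoders on ground states \cite{Abuali}. These studies are numerical. Their
training is cheap, but their testing needs many configurations at many
temperatures. Each histogram of $R$ in Ref.~\cite{LTJ} uses about $10^4$
configurations at a temperature tuned close to $T_c$.

It is natural to ask how far the testing stage can be reduced. Here we reduce it
to one configuration, with no tuning, by letting the temperature vary across the
lattice. Gradients were introduced for percolation in Ref.~\cite{SRG}, analyzed
rigorously there by Nolin \cite{Nolin}, and applied to thermal transitions in
Ref.~\cite{BH}. The closest earlier work is that of Bonati, D'Elia, and Vicari
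\cite{BDV}. They simulated Potts models in the geometry used below and proposed
to estimate $T_c$ from averaged profiles. They also conjectured, with numerical
support, that a gradient $\gamma$ smears a 2D first order transition over a
distance $\gamma^{-1/3}$.

We prove that for every $Q\ge2$ a NN trained on ground states reads $T_c$, the
order of the transition, and the jump of the magnetization from a single
configuration (Theorem~\ref{thm:NN}). The main step is to determine the front
between the two phases for all $Q>4$ (Theorems~\ref{thm:profile} and
\ref{thm:front}). Its width is $\gamma^{-1/4}$ and its profile is an error
function. This is the behavior that capillary wave theory predicts for an
interface under gravity \cite{BLS,LH}, and we derive it from the Potts
Hamiltonian. Our principal input is the theorem of Dober, Glazman, and Ott on the
interface at uniform temperature $T_c$ \cite{DGO}. The idea of treating a weak
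field as a tilt of the interface law is familiar from prewetting in the Ising
model \cite{GG,IOSV}.

\section{Microscopic models, observables, and methods}

The lattice is a cylinder with sites $(x,y)$, where $x\in\mathbb Z/N\mathbb Z$
and $0\le y\le L$. Here $N=\lfloor\alpha L\rfloor$ and $\alpha>0$ is fixed. The
Potts variables $\sigma_i\in\{1,\dots,Q\}$ equal $1$ on the bottom row, and the
top row is free. A configuration has weight
\begin{equation}
\exp\Big(\sum_{e=\langle ij\rangle}\beta(y_e)\,\delta_{\sigma_i,\sigma_j}\Big),
\qquad \beta(y)=b(y/L),
\label{eq:model}
\end{equation}
where $y_e$ is the height of the midpoint of the edge $e$. The profile
$b:[0,1]\to(0,\infty)$ is any $C^1$ function with $b'<0$ and
$b(1)<\beta_c<b(0)$, where $\beta_c=1/T_c$. Thus one only needs an interval that
contains $T_c$. Define $y_c$ by $\beta(y_c)=\beta_c$, and let
$\gamma=|\beta'(y_c)|$, which is proportional to $1/L$. Our observables are the
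fractions $f_j(y)$ of sites in row $y$ that carry the value $j$.

We use the random-cluster representation \cite{Grimmett}. Each edge is open
($\omega_e=1$) or closed ($\omega_e=0$), and $\omega$ has weight
$Q^{\#\text{clusters}}\prod_e v_e^{\omega_e}$ with $v_e=e^{\beta(y_e)}-1$. The
sites of the bottom row are wired, that is, counted as connected. The spins are
recovered by giving the \emph{bottom cluster} the value $1$ and all other
clusters independent uniform values. Conditioning on some edges produces a
random-cluster measure on the others. These measures are positively associated,
and they increase stochastically with the weights and with the wiring of the
boundary. We refer to these standard facts as \emph{monotonicity}.

Let $\phi^1_\beta$ and $\phi^0_\beta$ be the wired and free measures on
$\mathbb Z^2$ at uniform $\beta$. The spontaneous magnetization is
$m(\beta)=\phi^1_\beta(0\leftrightarrow\infty)$. Let $m_k(\beta)$ be the
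probability that $0$ is connected to the boundary of the wired box
$\Lambda_k=[-k,k]^2$. We use four known results.

\begin{itemize}
\item[(I1)] One has $\beta_c=\ln(1+\sqrt Q)$ \cite{BD}. The function $m$ is
nondecreasing, zero below $\beta_c$, positive above it, and continuous on
$[\beta_c,\infty)$. Moreover $m_k\downarrow m$ as $k\to\infty$ \cite{Grimmett}.

\item[(I2)] For $\beta<\beta_c$ there is $c>0$ with $m_k(\beta)\le e^{-ck}$
\cite{DRT}.

\item[(I3)] For $Q\le4$ one has $m(\beta_c)=0$ \cite{DST}. For $Q>4$ one has
$m_*:=m(\beta_c)>0$ and
$\phi^0_{\beta_c}(0\leftrightarrow\partial\Lambda_k)\le e^{-ck}$ \cite{DGHMT}.
Let $\rho^1$ and $\rho^0$ be the densities of open edges in $\phi^1_{\beta_c}$
and $\phi^0_{\beta_c}$, and write $\sqrt Q=2\cosh\lambda$ with $\lambda>0$.
Baxter's formulas \cite{Baxter}, proved in Ref.~\cite{DA}, read
\begin{equation}
m_*=\prod_{j\ge1,\ 4\nmid j}(1-e^{-2\lambda j}),\qquad
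\rho^1-\rho^0=\tanh\frac\lambda2\,\prod_{j\ge1}\tanh^2(j\lambda).
\label{eq:baxter}
\end{equation}

\item[(I4)] Let $Q>4$ and $\beta=\beta_c$. Attach a wired boundary to the lower
half of $\Lambda_n$ and leave the upper half free. Let $\Gamma$ be the interface
between the cluster of the wired boundary and the dual cluster of the free
boundary. After dividing $x$ by $n$ and $y$ by $\sqrt n$, the upper and lower
envelopes of $\Gamma$ converge in law, in the uniform norm, to the same Brownian
bridge on $[-1,1]$ \cite{DGO}. We denote its variance per unit length by
$D=D(Q)>0$.
\end{itemize}

For $Q>4$ the latent heat per site is $\Delta=2(\rho^1-\rho^0)/p_c$, where
$p_c=1-e^{-\beta_c}$. We define the two lengths
\begin{equation}
w=\Big(\frac{D}{4\gamma\Delta}\Big)^{1/4}\propto L^{1/4},\qquad
\xi=\frac{2w^2}{D}\propto L^{1/2}.
\label{eq:scales}
\end{equation}
All limits are taken as $L\to\infty$ with $Q$, $b$, and $\alpha$ fixed. ``With
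high probability'' means with probability tending to one. Positive constants $c$
and $C$ do not depend on $L$. We suppress the rounding of lengths to integers and
shifts by a bounded number of lattice spacings.

\section{The analytic results}

We first describe a typical configuration of the model (\ref{eq:model}), and then
turn to the NN.

\subsection{The results for the Potts model in a gradient}

Let $\Phi$ be the standard normal distribution function, and set
\begin{equation}
M(y)=\begin{cases}
m(\beta(y)), & Q\le4,\\[2pt]
m\big(\max\{\beta(y),\beta_c\}\big)\,\Phi\big((y_c-y)/w\big), & Q>4.
\end{cases}
\label{eq:M}
\end{equation}

\begin{theorem}\label{thm:profile}
For every $Q\ge2$, in probability,
\[
\max_{\sqrt L\le y\le L}\ \max_j\Big|f_j(y)-M(y)\,\delta_{j,1}
-\frac{1-M(y)}{Q}\Big|\longrightarrow0 .
\]
\end{theorem}

\begin{theorem}\label{thm:front}
Let $Q>4$, and let $H(x)$ be the height of the highest site of the bottom cluster
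in column $x$. The finite-dimensional distributions of
$t\mapsto(H(t\xi)-y_c)/w$ converge to those of the stationary
Ornstein--Uhlenbeck process $X$, the centered Gaussian process with covariance
$e^{-|t-t'|}$.
\end{theorem}

The proof rests on the fact that, in a window of size $\xi\times w$, the gradient
changes the critical measure only by a bounded factor. This factor can be
computed from (I4). A recursion in the height then shows that the front stays in
such windows.

In the proofs, heights are measured from the row $\lceil y_c\rceil$, and $Q>4$
until stated otherwise. Write $v_e=\sqrt Q\,e^{h(y_e)}$. Then $h$ is decreasing,
it changes sign between $-1$ and $0$, and
\begin{equation}
h(y)=-gy\,(1+o(1))+O(1/L)\quad\text{for }|y|\le\sqrt L,\qquad g=\gamma/p_c .
\label{eq:h}
\end{equation}
Planar duality replaces $v_e$ by $Q/v_e$ and exchanges the wired and free ends.
After a reflection, the dual configuration is therefore a model of the same form,
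with $h(y)$ replaced by $-h(-y)$. Lemmas~\ref{lem:compare}--\ref{lem:small} use
only the properties of $h$ just listed, so they also hold for the dual
configuration.

\subsubsection{The comparison with a finite window}

For $K\ge2$ put $n=K\xi$ and $d=Kw/2$, and define
\[
B=[-n,n]\times[-2d,2d],\qquad B_0=[-n,n]\times[-2d,-d].
\]
Let $\nu^+$ be the measure on $B$ with weights $v_e$ whose bottom and lateral
sides are wired together and whose top is free. Let $\nu^-$ be the measure with
only the bottom wired. Given finitely many \emph{targets}
$Z_i\subset B\setminus B_0$, let $A$ be the event that each target meets the
cluster of the wired boundary. We also use three events determined by the edges
of $B$:
\begin{itemize}
\item $A^\circ$: each target has a site that is connected in $B$ to the bottom or
a lateral side, but not to the top side;
\item $S$: there is an open left--right crossing of $B_0$;
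\item $A^\flat$: $S$ occurs, and each target is connected in $B$ to the lowest
such crossing.
\end{itemize}

\begin{lemma}\label{lem:compare}
Let $P$ be the measure on $B$ with weights $v_e$ and any boundary condition. Then
\[
P(A^\circ)\le\nu^+(A),\qquad P(A^\flat\mid S)\ge\nu^-(A).
\]
The first inequality remains true if the weights of $P$ are lowered.
\end{lemma}

\begin{proof}
Reveal the set $V$ of sites connected in $B$ to the top side, and all edges
touching $V$. The edges leaving $V$ are closed. By monotonicity, the law of the
remaining edges is dominated by $\nu^+$ conditioned on all edges touching $V$
being closed, and hence by $\nu^+$. On $A^\circ$ the remaining edges realize $A$.
This proves the first inequality.

For the second, reveal the lowest crossing of $B_0$ and the edges below it. The
law of the edges above it dominates $\nu^-$ conditioned on all revealed edges
being open. Under that conditioned measure, $A$ has probability at least
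$\nu^-(A)$, and it means that every target is connected to the crossing.
\end{proof}

\subsubsection{The front inside a window}

\begin{lemma}\label{lem:window}
The following hold with errors $o(1)$ that vanish when first $L\to\infty$ and
then $K\to\infty$.
\begin{itemize}
\item[(a)] For the single target $[-n/2,n/2]\times[d,2d]$, one has
$\nu^+(A)=o(1)$.
\item[(b)] For the targets $\{t_i\xi\}\times[s_iw,2d]$ with fixed $t_i,s_i$, one
has
\begin{equation}
\nu^+(A)-o(1)\le\pi\le\nu^-(A)+o(1),
\label{eq:sandwich}
\end{equation}
where $\pi=P(X_{t_i}\ge s_i\text{ for all }i)$.
\item[(c)] For the single target $\{(0,y)\}$, Eq.~(\ref{eq:sandwich}) holds with
$\pi=m_*\Phi(-y/w)$, uniformly for bounded $y/w$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: auxiliary measures.} Let $\mu_0^\pm$ be the critical measure of
(I4) in a square centered at $(0,\pm2d)$. Its width is chosen so that the lateral
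sides of $B$ lie on its wired boundary for $\mu_0^+$ and on its free boundary for
$\mu_0^-$. Fix $K'>K$. Let $\mu^\pm$ be obtained by changing the weights from
$\sqrt Q$ to $v_e$ in the band $|y|\le K'w$. We claim that
\begin{equation}
\mu^+(A)\ge\mu^+(S)\,\nu^+(A),\qquad
\mu^-(A)\le\nu^-(A)+\mu^-(\text{the wired cluster meets the top of }B).
\label{eq:aux}
\end{equation}
The first bound follows by revealing the lowest crossing as in
Lemma~\ref{lem:compare}. The lateral sides are now wired, so the comparison is
with $\nu^+$. The second follows by revealing $V$. The lateral sides are now
free, so the comparison is with $\nu^-$.

\emph{Step 2: the density.} The density of $\mu^\pm$ with respect to $\mu_0^\pm$
is proportional to $e^W$, where $W=\sum_e h(y_e)\omega_e$ and the sum runs over
the band. There are $O(\xi w)$ terms, each of size $O(gw)$. By
Eq.~(\ref{eq:scales}),
\begin{equation}
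(\rho^1-\rho^0)\,g\,\xi w^2=\tfrac14 .
\label{eq:quarter}
\end{equation}
Hence $\sum_e|h(y_e)|$ is bounded by a constant depending on $K$ and $K'$.

Under $\mu_0^\pm$, condition on $\Gamma$. The edges below and above $\Gamma$ then
follow independent critical measures, wired below and free above. Call an edge
regular if it is farther than $k$ from $\Gamma$ and from the boundary of the
square. By (I4), for fixed $k$ the fraction of irregular edges in the band tends
to zero in probability.

By monotonicity, a regular edge below $\Gamma$ is open with conditional
probability between $\rho^1$ and $\rho^1+\epsilon_k$, where $\epsilon_k\to0$ as
$k\to\infty$. Two such edges farther than $3k$ apart are both open with
probability at most $(\rho^1+\epsilon_k)^2$, as one sees by wiring a box around
each. Their covariance thus lies in $[0,3\epsilon_k]$. Above $\Gamma$ the same
argument applies to closed edges, with $1-\rho^0$ in place of $\rho^1$.
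Chebyshev's inequality, with $L\to\infty$ and then $k\to\infty$, gives
\[
W-\rho^0\sum_e h(y_e)-(\rho^1-\rho^0)\sum_{e\text{ below }\Gamma}h(y_e)
\longrightarrow0
\]
in probability. Let $Y_t$ be the upper envelope of $\Gamma$ in column $t\xi$,
divided by $w$. There are two edges per unit area, so Eqs.~(\ref{eq:h}) and
(\ref{eq:quarter}) yield
\begin{equation}
W=\text{const}-\frac14\int_{-K}^{K}\min\{Y_t^2,K'^2\}\,dt+o(1).
\label{eq:tilt}
\end{equation}

As $W$ is bounded, the density of $\mu^\pm$ is within $o(1)$ in
$L^1(\mu_0^\pm)$ of a function of $\Gamma$. Probabilities conditional on $\Gamma$
may therefore be computed under $\mu_0^\pm$, with an error $o(1)$ on average.

\emph{Step 3: the limit of the interface.} Under $\mu_0^\pm$, (I4) shows that $Y$
converges to a Brownian bridge on $[-K,K]$. Both its ends are at height $\pm K$,
and its variance per unit time is $D\xi/w^2=2$. Under $\mu^\pm$ this limit is
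reweighted by the exponential of (\ref{eq:tilt}). As $K'\to\infty$ the weight
converges boundedly to $\exp(-\frac14\int Y_t^2dt)$. By Girsanov's formula, the
resulting law is that of the bridge of the diffusion $X$, which has drift $-X$
and variance $2$ per unit time. This bridge can be written as
\[
Y^\pm_t=X_t+(\pm K-X_{-K})\frac{\sinh(K-t)}{\sinh2K}
+(\pm K-X_K)\frac{\sinh(K+t)}{\sinh2K}.
\]
The two coefficients are nonnegative, and their sum is $\cosh t/\cosh K$. Also,
$\max_{|t|\le K}|X_t|=o(K)$ in probability. Hence, with probability tending to
one as $K\to\infty$,
\begin{equation}
\min Y^+>-K/3,\qquad \max Y^-<K/3,\qquad
\max_{|t|\le K/2}|Y^\pm_t-X_t|\le4Ke^{-K/2}.
\label{eq:bridge}
\end{equation}

\emph{Step 4: conclusion.} Suppose that $\Gamma$ stays above $-Kw/3$. Then $S$
can fail only through a dual path of length at least $d$ below $\Gamma$. The
critical measure there dominates $\phi^1_{\beta_c}$, whose dual is
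$\phi^0_{\beta_c}$. By (I3), such a path has probability at most $Cne^{-cd}$.
With (\ref{eq:bridge}), this shows that $\mu^+(S)\to1$ and that the last term of
(\ref{eq:aux}) tends to zero. Here the limits in $L$, $K'$, and $K$ are taken in
this order.

It remains to evaluate $\mu^\pm(A)$. In cases (a) and (b) the event $A$ is
decided by $Y$ outside an event of vanishing probability, and (\ref{eq:bridge})
gives the limits $0$ and $\pi$. In case (c), a site above $\Gamma$ is not in the
wired cluster. A site below $\Gamma$ and farther than $k$ from it belongs to that
cluster with conditional probability between $m_*$ and $m_k(\beta_c)$. The limit
of $Y_0$ has no atoms. So along any sequence with $y/w\to s$ the limit is
$m_*P(Y_0^\pm>s)$. As $K\to\infty$ this tends to $m_*\Phi(-s)$, uniformly in $s$.
\end{proof}

\subsubsection{The localization of the front}

We return to the cylinder. Although Lemma~\ref{lem:window} contains no rate of
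convergence, it implies an exponential tail on the scale $w$.

\begin{lemma}\label{lem:tail}
For all large $L$, every row $j\ge0$, every $s\ge0$, and every interval $I$ of at
most $\xi$ columns,
\[
P\big(I\times[j+sw,\infty)\text{ is connected to row }j\big)\le Ce^{-cs}.
\]
\end{lemma}

\begin{proof}
Fix $K$ so that the probability in Lemma~\ref{lem:window}(a) is at most
$\epsilon=12^{-4}$ for large $L$. Extend the cylinder upward by edges of weight
zero. Let $U$ be the set of sites connected to row $j$, and put
\[
u_k=P\big(U\text{ meets }[-n/2,n/2]\times[j+kd,\infty)\big).
\]
For $k\ge4$, let $B'$ be the window $B$ shifted upward by $j+(k-1)d$. It extends
from height $j+(k-3)d$ to height $j+(k+1)d$. Since $h$ decreases, its weights are
at most those of $B$.

Suppose that the event defining $u_k$ occurs. One possibility is that $U$ meets
$[-n,n]\times[j+(k+1)d,\infty)$. By horizontal translation invariance this has
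probability at most $3u_{k+1}$. Otherwise $U$ avoids the top of $B'$, and both of
the following occur:
\begin{itemize}
\item the event $A^\circ$ in $B'$, for the shifted target of
Lemma~\ref{lem:window}(a);
\item the event that $B'$ is joined to row $j$ by an open path using no edge of
$B'$.
\end{itemize}
The second event depends only on edges outside $B'$, and it has probability at
most $3u_{k-3}$. Given those edges, the first has probability at most $\epsilon$
by Lemma~\ref{lem:compare}. Therefore
\begin{equation}
u_k\le3u_{k+1}+3\epsilon\,u_{k-3}\qquad(k\ge4).
\label{eq:recursion}
\end{equation}
Let $u=\max_{k\ge0}12^ku_k$, which is finite because $u_k=0$ for large $k$. For
$k\ge4$, Eq.~(\ref{eq:recursion}) gives $12^ku_k\le u/4+u/4$. The maximum is thus
attained at some $k\le3$, so $u_k\le12^{3-k}$ for all $k$. Since $d=Kw/2$ and
$n\ge\xi$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:small}
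Let $r=w\ln^3L$. With high probability, every cluster other than the bottom
cluster has diameter less than $r$, and so does every dual cluster other than
that of the top boundary.
\end{lemma}

\begin{proof}
Put $\ell=w\ln^2L$. We claim that, with high probability:
\begin{itemize}
\item[(i)] no open path in $\{y\ge0\}$ has vertical extent $\ell$ or more;
\item[(ii)] no cluster meeting $\{y\ge-2\ell\}$ has both vertical extent less
than $3\ell$ and diameter at least $r$.
\end{itemize}
Statement (i) follows from Lemma~\ref{lem:tail} and a union bound.

If (ii) fails, some site $z$ of height at least $-2\ell$ is connected in
$z+[-r/2,r/2]\times[-3\ell,3\ell]$ to a lateral side, but not to the top or
bottom. In this rectangle $h\le C\ell/L$. Reveal the clusters of the top and
bottom sides, as in Lemma~\ref{lem:compare}. The probability is then bounded by
that of a connection from $z$ to the lateral sides when these are wired, the
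other sides are free, and $h\equiv C\ell/L$. Removing the wiring and setting
$h=0$ changes probabilities by a factor of at most
$Q^{C\ell}e^{C\ell^2r/L}=e^{o(r)}$. By (I3) the bound is $e^{-cr+o(r)}$, and a
union bound over $z$ proves (ii).

Assume (i), (ii), and their duals, and consider a cluster other than the bottom
one. If it lies in $\{y\ge-2\ell\}$, then (i) and (ii) bound its diameter by $r$.
Otherwise, the dual circuit that separates it from the bottom row has a point
below $-2\ell$. By the duals of (i) and (ii), this circuit has diameter less than
$r$. It is then contractible and encloses the cluster, which is also of diameter
less than $r$. Dual clusters are treated symmetrically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:front}]
Call the window $B$ \emph{bad} if the bottom cluster meets its top side or if $S$
fails. The failure of $S$ requires a vertical dual crossing of $B_0$. So
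Lemma~\ref{lem:tail} and its dual give
\begin{equation}
P(B\text{ is bad})\le CKe^{-cK}.
\label{eq:bad}
\end{equation}
The same bound holds for the probability that $H(x)\ge2d$ for some $|x|\le n$.

Let $E$ be the event that $H(t_i\xi)\ge s_iw$ for all $i$, and take the targets
of Lemma~\ref{lem:window}(b). If $H<2d$ on $[-n,n]$, then $E$ implies $A^\circ$.
Conversely, on the event of Lemma~\ref{lem:small} every crossing of $B_0$ belongs
to the bottom cluster, because $2n>r$. There $A^\flat$ implies $E$. By
Lemma~\ref{lem:compare},
\[
\nu^-(A)-CKe^{-cK}-o(1)\le P(E)\le\nu^+(A)+CKe^{-cK}.
\]
Lemma~\ref{lem:window}(b) completes the proof.
\end{proof}

\subsubsection{The profile of a single configuration}

\begin{lemma}\label{lem:average}
Suppose that each column $x$ has an event $E_x$, determined by the edges of a
rectangle of width at most $C\sqrt L$ centered on that column. Suppose that,
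given the edges outside its rectangle, $E_x$ has probability at most $\pi$. Then
for each $\delta>0$ and large $L$, the fraction of columns for which $E_x$ occurs
exceeds $\pi+\delta$ with probability at most $e^{-c\sqrt L}$.
\end{lemma}

\begin{proof}
Discard $O(\sqrt L)$ columns. Split the rest into $O(\sqrt L)$ classes, each
consisting of order $\sqrt L$ columns with disjoint rectangles. Within a class,
the indicators are dominated by independent Bernoulli variables of mean $\pi$.
Apply Hoeffding's inequality to each class.
\end{proof}

This bound is small enough to be applied to all rows at once.

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
We consider only rows at distance at least $\sqrt L$ from the bottom. Let
$\theta(y)$ be the fraction of row $y$ that lies in the bottom cluster. We first
show that $\max_y|\theta(y)-M(y)|\to0$ in probability. Fix $\delta>0$.

\emph{An upper bound.} Let $\theta_k(y)\ge\theta(y)$ be the fraction of sites of
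row $y$ whose cluster reaches distance $k$ from them. By (I1), (I3), and Dini's
theorem, $m_k\to m$ uniformly on $[\beta_c,b(0)]$. For $Q\le4$ the convergence is
uniform on all of $[b(1),b(0)]$. Compare the box of radius $k$ around each site
with the wired box, and apply Lemma~\ref{lem:average}. For a large fixed $k$,
with high probability,
\begin{equation}
\theta(y)\le\theta_k(y)\le m(\beta(y))+\delta .
\label{eq:upper}
\end{equation}
This holds for all $y<0$ if $Q>4$, and for all $y$ if $Q\le4$.

Now let $Q>4$. Choose $s_0$ so large that $\Phi(-s_0)$ and the bounds of the form
$Ce^{-cs_0}$ below are less than $\delta^2$.

\emph{Rows $y\ge s_0w$.} Here $\theta(y)$ is at most the fraction of columns with
$H(x)\ge s_0w$. By Lemma~\ref{lem:tail} and Markov's inequality, this fraction is
at most $\delta$ with probability at least $1-\delta$. Also $M(y)\le\delta^2$.

\emph{Rows $|y|\le s_0w$.} Choose $K>2s_0$ so that the errors in
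Lemma~\ref{lem:window}(c) are below $\delta$ and the bound (\ref{eq:bad}) is
below $\delta^2$. Center a copy of $B$ on each column $x$. With probability at
least $1-\delta$, the fraction of bad windows is at most $\delta$. This event
does not depend on $y$.

Take the target $(x,y)$ in a window that is not bad, and assume the event of
Lemma~\ref{lem:small}. If $(x,y)$ is in the bottom cluster, then $A^\circ$
occurs. If it is not, then $S\setminus A^\flat$ occurs. By
Lemma~\ref{lem:compare}, given the edges outside the window these events have
probabilities at most $\nu^+(A)$ and $1-\nu^-(A)$. Lemma~\ref{lem:average} now
gives $|\theta(y)-m_*\Phi(-y/w)|\le3\delta$ for all these rows. By (I1),
$M(y)=m_*\Phi(-y/w)+o(1)$ here.

\emph{Rows $y\le-s_0w$.} In view of (\ref{eq:upper}), only a lower bound is
needed. For a site $z=(x,y)$, look for an open circuit that surrounds the segment
$[x-r,x+r]\times\{y\}$ inside the rectangle
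\[
[x-3r,x+3r]\times[\,y-2r,\ \min\{y+2r,-2\}\,].
\]
All couplings in this rectangle are at least
$\tilde\beta=\max\{\beta_c,\beta(y+2r)\}$. Given the outermost such circuit and
all edges outside it, $z$ is connected to the circuit with probability at least
$m(\tilde\beta)=m(\beta(y))-o(1)$. By Lemma~\ref{lem:average}, the fraction of
sites of row $y$ that have a circuit but are not connected to the outermost one
is at most $1-m(\beta(y))+\delta$. By Lemma~\ref{lem:small}, all these circuits
belong to the bottom cluster.

If $z$ has no circuit, a dual path runs from the segment out of the rectangle.
Either it reaches the dual row at height $-3/2$, or it has diameter at least $r$.
In the second case it belongs to the top dual cluster by Lemma~\ref{lem:small}.
In both cases $[x-r,x+r]\times(-\infty,-s_0w]$ is dual-connected to that dual
row. This event does not depend on $y$, and by the dual of Lemma~\ref{lem:tail}
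it has probability at most $Ce^{-cs_0}$. With probability at least $1-\delta$ it
occurs for a fraction at most $\delta$ of the columns. Then
$\theta(y)\ge m(\beta(y))-2\delta$ for all these rows, while
$|M(y)-m(\beta(y))|\le\delta^2$.

\emph{The case $Q\le4$.} Choose $\eta>0$ with $m(\beta_c+\eta)\le\delta$. For
rows with $\beta(y)\le\beta_c+\eta$, Eq.~(\ref{eq:upper}) suffices. For the other
rows we repeat the circuit argument with $r=\ln^2L$. By (I2) and duality, with
high probability the region $\{\beta\ge\beta_c+\eta/2\}$ contains no dual path of
diameter $r$. All the circuits therefore exist. They also belong to the bottom
cluster, since a dual circuit separating one of them from the bottom row would
contain such a path. Thus $\theta(y)\ge m(\beta(y))-\delta$ in every row.

\emph{From clusters to spins.} For $Q>4$, all clusters other than the bottom one
have diameter less than $r$. For $Q\le4$, the bounds above give
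$\theta_k(y)-\theta(y)\le2\delta$. So in both cases, apart from a fraction
$2\delta$ of each row, the sites outside the bottom cluster lie in clusters with
at most $r$ sites in that row. These clusters receive independent uniform values.
By Hoeffding's inequality, their contribution to $f_j(y)$ deviates from its
conditional mean by more than $\delta$ with probability at most
\begin{equation}
2\exp(-2\delta^2N/r).
\label{eq:colors}
\end{equation}
Take a union bound over $j$ and $y$, and let $\delta\to0$.
\end{proof}

\subsection{The results of NN methods}

From now on, heights are again measured from the bottom row.

\subsubsection{The training sets, labels, and outputs}

The input of the NN is one row of Potts variables, one-hot encoded. It passes
through any number of convolutional layers with kernel size one, ReLU activation,
and at least $Q$ channels. These are followed by average pooling over the row and
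a dense softmax layer with outputs $a_1,\dots,a_Q$.

As in Ref.~\cite{LTJ}, the training set consists of the $Q$ ground states, the
loss is the cross entropy, and the observable is $R=(\sum_ja_j^2)^{1/2}$. We
regularize by smoothing the labels. The label of the $s$th ground state has
$1-\varepsilon$ in position $s$ and $\varepsilon/(Q-1)$ elsewhere, for a fixed
$0<\varepsilon<1-1/Q$.

\begin{lemma}\label{lem:NN}
Let $\kappa=\ln[(1-\varepsilon)(Q-1)/\varepsilon]>0$. Every NN that minimizes the
loss returns $a_j=e^{\kappa f_j}/\sum_ie^{\kappa f_i}$ on a row with fractions
$f_1,\dots,f_Q$.
\end{lemma}

\begin{proof}
The cross entropy is smallest exactly when the outputs equal the labels. This is
attainable, since the convolutional layers can copy their input. The vector
entering the softmax for the $s$th ground state is then
$z^{(s)}_j=\kappa\delta_{j,s}+c_s$ for some constant $c_s$. Before pooling, the
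features at a site depend only on its own value, and the pooling and dense maps
are affine. A general row therefore produces the vector $\sum_sf_sz^{(s)}$.
\end{proof}

For the fractions $f_j=m\delta_{j,1}+(1-m)/Q$, the norm of the output is
\begin{equation}
F(m)=\frac{\sqrt{e^{2\kappa m}+Q-1}}{e^{\kappa m}+Q-1}.
\end{equation}
We have $F(0)=1/\sqrt Q$. The derivative $F'(m)$ has the sign of
$e^{\kappa m}-1$, so $F$ is strictly increasing for $m\ge0$.

\subsubsection{The critical temperatures and the nature of the transitions}

The testing set consists of the rows $y\ge\sqrt L$ of one configuration drawn
from (\ref{eq:model}). Let $R(y)$ be the norm of the output on row $y$, and let
\[
J=\max_y\big[R(y)-R(y+\lfloor\sqrt L\rfloor)\big].
\]
For fixed $0<m_1<m_2$, let $N_{\rm tr}$ be the number of rows with
$F(m_1)\le R(y)\le F(m_2)$. It is the content of the trough of the histogram
of $R$.

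\begin{theorem}\label{thm:NN}
For every $Q\ge2$ and every NN that minimizes the loss,
\begin{equation}
\max_y|R(y)-F(M(y))|\longrightarrow0
\label{eq:main}
\end{equation}
in probability. Moreover, with all limits in probability:
\begin{itemize}
\item[(a)] \emph{Order.} If $Q\le4$, then $J\to0$. If $Q>4$, then
$J\to F(m_*)-F(0)$. The rule ``first order if and only if $J>F(1/3)-F(0)$'' is
correct with high probability.

\item[(b)] \emph{Histogram.} If $Q\le4$ and $m_1<m(b(0))$, then
$N_{\rm tr}\ge cL$ with high probability. If $Q>4$ and $m_2<m_*$, then
\[
\Big(\frac{4\gamma\Delta}{D}\Big)^{1/4}N_{\rm tr}\longrightarrow
\Phi^{-1}(m_2/m_*)-\Phi^{-1}(m_1/m_*).
\]

\item[(c)] \emph{Critical temperature.} If the rule in (a) answers
``continuous'', let $\hat y$ be the highest row with $R\ge F(0)+1/\ln L$.
Otherwise put $\hat m=F^{-1}(F(0)+J)$, and let $\hat y$ be the highest row with
$R\ge F(\hat m/2)$. Then $\hat T=1/\beta(\hat y)\to T_c$. For $Q>4$ one has in
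addition $\hat m\to m_*$ and $L^{3/4}(\hat T-T_c)\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:NN}, $R$ is a Lipschitz function of the fractions $f_j$. So
Eq.~(\ref{eq:main}) follows from Theorem~\ref{thm:profile}.

(a) For $Q\le4$, $M$ is a continuous function of $y/L$, and hence $J\to0$. Let
$Q>4$. Rows with $y\le y_c-2\sqrt L$ contribute $o(1)$ to $J$, by the continuity
of $m$ on $[\beta_c,\infty)$. For all other rows $0\le M\le m_*+o(1)$. Since
$w\ll\sqrt L$, the row $y=y_c-\sqrt L/2$ attains $F(m_*)-F(0)$ in the limit.
Finally, $e^{-2\lambda}<2/5$ for $Q\ge5$, so Eq.~(\ref{eq:baxter}) gives
$m_*\ge1-\sum_{j\ge1}e^{-2\lambda j}>1/3$.

(b) For $Q\le4$, continuity gives an interval of values of $y/L$ on which $M$
stays in a compact subset of $(m_1,m_2)$. For $Q>4$ and any small $\delta>0$,
with high probability $N_{\rm tr}$ lies between the numbers of rows with
$M(y)\in[m_1+\delta,m_2-\delta]$ and with $M(y)\in[m_1-\delta,m_2+\delta]$. These
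rows satisfy $|y-y_c|=O(w)$, where $M(y)=m_*\Phi((y_c-y)/w)+o(1)$. Count them and
let $\delta\to0$.

(c) For $Q>4$, part (a) gives $\hat m\to m_*$. As $\Phi$ is strictly increasing
and $\Phi(0)=1/2$, Eq.~(\ref{eq:main}) implies $(\hat y-y_c)/w\to0$. Since $w/L$
is proportional to $L^{-3/4}$, the claim follows.

For $Q\le4$, fix a small $\eta>0$. By Eq.~(\ref{eq:main}), the rows with
$\beta(y)\ge\beta_c+\eta$ exceed the threshold with high probability. By (I2),
with high probability all clusters meeting the rows with
$\beta(y)\le\beta_c-\eta$ have diameter less than $\ln^2L$. The bound
(\ref{eq:colors}) with $\delta=L^{-1/3}$ then gives $R\le F(0)+CL^{-1/3}$ on all
those rows, which is below the threshold. Hence
$|\beta(\hat y)-\beta_c|\le\eta+o(1)$.
\end{proof}

\section{Discussions and Conclusions}

We have proved that a NN trained on ground states locates and classifies the
transition of every 2D ferromagnetic Potts model on the square lattice, including
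the borderline cases $Q=4$ and $Q=5$. Compared with
Refs.~\cite{LTJ,TLZJ,TPTJ,TTJ}, the testing stage shrinks from a scan over
temperatures and sizes to one configuration of one lattice. By
Eq.~(\ref{eq:main}), that configuration also yields the magnetization curve over
the whole range of temperatures that it spans.

Our results also decide the scaling conjecture of Ref.~\cite{BDV} for a linear
temperature profile in these models. According to that conjecture, the mean row
magnetization tends to a nontrivial crossover function of
$(y-y_c)\gamma^{1/3}$. Theorem~\ref{thm:profile} shows that for every $Q>4$ the
limit in this variable is a step function. The nontrivial limit occurs in the
variable $(y-y_c)\gamma^{1/4}$, and it equals $m_*\Phi((y_c-y)/w)$.
Theorem~\ref{thm:front} explains the difference. The conjecture follows from
scaling both directions alike, whereas the front has two lengths,
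$w\propto\gamma^{-1/4}$ across it and $\xi\propto\gamma^{-1/2}$ along it.

Some limitations should be kept in mind. The theorems are asymptotic at fixed $Q$
and give no explicit lattice size. For a transition as weak as that at $Q=5$, we
expect the necessary $L$ to be very large. We assume an equilibrium configuration
and a NN at the minimum of its loss, and we do not analyze the time needed to
obtain either. Our NN also differs from that of Ref.~\cite{LTJ}, which has
$3\times3$ kernels and $L^2$ regularization.

A natural next step is to find the scaling form of $R$ near $y_c$ for $Q\le4$.
Scaling theory predicts a width $\gamma^{-\nu/(1+\nu)}$ there \cite{BDV}, so one
configuration may also determine the correlation length exponent $\nu$.

\end{document}
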